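\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\br}{\mathbf{r}}
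\newcommand{\bs}{\mathbf{s}}
\newcommand{\bsg}{\bar\sigma}
\newcommand{\tY}{\widetilde Y}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\Real}{\mathrm{Re}\,}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\sf\Large Convergence of explicit difference schemes}\medskip

{\sf\Large for relaxation systems and conservation laws}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip\hrule\bigskip

\begin{quote}
{\footnotesize{\sf Abstract:}
We prove that explicit three-point schemes with nondegenerate numerical viscosity converge to the entropy solution of a general strictly hyperbolic system with a convex entropy and genuinely nonlinear or linearly degenerate fields, for all data of small total variation near a nonsonic state. The scheme may discretize the system itself or a stiff relaxation approximation of it. The price is a slightly stronger CFL condition: for analytic fluxes, $\Delta t/\Delta x\le|\log\Delta x|^{-s}$ with $s>1$. The proof combines Glimm- and Goodman-type estimates into a uniform bound in $BV+L^2$.}
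\end{quote}
\bigskip\hrule\bigskip

\section{Introduction}

Consider the relaxation system
\begin{equation}\label{relax}
 w_t+F(w)_x=\varepsilon^{-1}Q(w),\qquad w=(u,v)\in\R^n\times\R^r,
\end{equation}
with $F=(f,\tilde f)$ and $Q=(0,q)$ smooth near $w=0$. The zeros of $q$ are the equilibria $w^*(u)=(u,v^*(u))$, and the formal limit $\varepsilon\to0$ is the {\sf relaxed system}
\begin{equation}\label{relaxed}
 u_t+f^*(u)_x=0,\qquad f^*:=f\circ w^*.
\end{equation}
We allow $r=0$, in which case \eqref{relax} and \eqref{relaxed} are the same system.

Mascia and Zumbrun \cite{MZ} proved that a single weak shock profile of \eqref{relax} is spectrally stable. Behind such results lies a larger question. Do dissipative approximations of \eqref{relaxed}, and above all those that are actually computed, follow its entropy solution through arbitrarily many shocks and interactions? We study this question for the explicit scheme
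\begin{equation}\label{scheme}
 w_j^{N+1}=w_j^N-\tau\bigl(\Phi(w_j^N,w_{j+1}^N)-\Phi(w_{j-1}^N,w_j^N)\bigr)+\tau Q(w_j^N),
 \qquad \tau=\frac{\Delta t}{\Delta x}.
\end{equation}
This is a discretization of \eqref{relax} with $\varepsilon=\Delta x$; any fixed ratio $\varepsilon/\Delta x$ can be absorbed in $Q$. For $r=0$ it is the general conservative three-point scheme for \eqref{relaxed}.

The hypotheses {\sf A}, {\sf B} and {\sf C} concern \eqref{relax}, \eqref{relaxed} and \eqref{scheme}. All are imposed near $w=0$.
\medskip

{\sl\noindent
{\sf A.} $q(0)=0$ and $\diff_vq(0)$ is invertible. There is a smooth entropy pair, $\diff\eta\,\diff F=\diff\psi$, with $A_0:=\diff^2\eta(0)>0$ and $\diff_v\eta\cdot q\le-c|q|^2$ for some $c>0$.\\
{\sf B.} The eigenvalues $\lambda_1(u),\dots,\lambda_n(u)$ of $\diff f^*(u)$ are real and distinct. Each field is genuinely nonlinear or linearly degenerate.\\
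{\sf C1.} $\Phi$ is smooth, $\Phi(w,w)=F(w)$, and the numerical viscosity $B:=\frac12(\diff_1\Phi-\diff_2\Phi)(0,0)$ satisfies $\Real(A_0B)>0$.\\
{\sf C2.} $\lambda_i(0)\ne0$ for each genuinely nonlinear field.}

\begin{remark}
Hypothesis {\sf A} is the entropy structure of \cite{Y}. The speeds $\lambda_i$ may be characteristic for $\diff F$. Hypothesis {\sf C1} holds for the Rusanov flux $\frac12(F(w)+F(w'))-c(w'-w)$, which for $r=0$ gives the relaxed upwind scheme of Jin and Xin \cite{JX}. It holds for upwind discretizations of discrete kinetic models with nonzero velocities. It also holds for $\Phi(w,w')=F(w)$ when all speeds are positive, which is Godunov's scheme in that case. For the full Euler equations, {\sf C2} says only that the reference state is not sonic.
\end{remark}

We measure a sequence $w=(w_j)$ by
\[
 \cV(w):=\inf_{(g_j)}\Bigl\{\sup_j|g_j|+\sum_j|g_{j+1}-g_j|+\sum_j|w_j-w^*(g_j)|^2\Bigr\}.
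\]

\begin{theorem}[Uniform bound]\label{thm:bound}
Assume {\sf A}, {\sf B}, {\sf C1--C2}. There are constants $\delta_0,\tau_0,C>0$ and a function $\varpi(\tau)$, which is $O(\tau^p)$ for every $p$, such that the following holds. If $\tau\le\tau_0$ and $\cV(w^0)<\delta\le\delta_0$, then
\[
 \cV(w^N)\le C\delta\qquad\text{as long as}\quad N\tau\,\varpi(\tau)\le1 .
\]
If $\Phi$ and $Q$ are analytic, then $\varpi(\tau)\le C_s\exp(-c_s\tau^{-1/s})$ for every $s>1$.
\end{theorem}

\begin{theorem}[Convergence]\label{thm:conv}
Assume {\sf A}, {\sf B}, {\sf C1--C2}. There is $\delta_1>0$ with the following property. Let $u^0\in L^1(\R)$ have total variation at most $\delta_1$, and let $w_j^0=w^*(u_j^0)$, where $u_j^0$ are its cell averages. Let $\Delta x\to0$ with either
\begin{itemize}
\item[(i)] $\tau\le\Delta x^{\,s}$ for some $s>0$, or
\item[(ii)] $\tau\le|\log\Delta x|^{-s}$ for some $s>1$, if $\Phi$ and $Q$ are analytic.
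\end{itemize}
Then the piecewise constant solutions of \eqref{scheme} converge in $L^1_{\rm loc}(\R)$, locally uniformly in $t\ge0$, to $w^*(u)$. Here $u$ is the entropy solution of \eqref{relaxed} with data $u^0$ given by the standard semigroup.
\end{theorem}

We now outline the proof. Put $t_N=N\tau$ and write
\[
 w_j^N=\cW(t_N,j)+h_j^N .
\]
The function $\cW$ is built from a state $g(t,x)$ and $2n$ positive wave densities $\rho_\alpha(t,x)$, one for each family and sign. The derivative $g_x$ is a sum of waves with these densities and of a remainder $\zeta$. Each density is transported at the speed of the travelling wave that it locally resembles, plus a correction proportional to $h$. The correction moves waves without changing their mass, and it damps $h$ where the waves are.

The construction uses a large gain $M$ and a small parameter $\mu$. We fix $M$ first, then $\mu\le1/M$, then $\tau_0\le\mu$, then a small $\vartheta$, and finally $\delta_0\ll\vartheta^2$. The sizes of the two parts of the solution are
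\begin{align*}
 \sM(T)&=\sup_{t\le T}\Bigl(\sum_\alpha\|\rho_\alpha\|_{L^1}+\|\zeta\|_{L^1}+\|\zeta\|_{L^\infty}\Bigr),\\
 \sH(T)&=\sup_{t_N\le T}\|h^N\|^2_{\ell^2}+\int_0^T\!\!\int\bigl(\Omega^2+|\theta|^2+\varrho|h|^2\bigr)\,dx\,dt .
\end{align*}
Here $\Omega$ is the local oscillation of $h$, $\theta$ is its nonequilibrium part, and $\varrho\ge\sum\rho_\alpha$ is a weight; see \eqref{defh} and \eqref{defvarrho}. We work under the a priori assumption
\begin{equation}\label{boot}
 \sM(T)\le\vartheta,\qquad \|h^N\|_{\ell^2}\le\vartheta\quad\text{for }t_N\le T .
\end{equation}
The symbol $o(1)$ denotes a quantity that tends to zero with $\vartheta$, for fixed $M$ and $\mu$.

\begin{proposition}[Glimm-type estimate]\label{prop:waves}
The wave system of Section \ref{sec:waves} can be continued as long as \eqref{boot} holds, and
\[
 \sM(T)\le C\delta+o(1)\,\sH(T).
\]
\end{proposition}

\begin{proposition}[Goodman-type estimate]\label{prop:pert}
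If \eqref{boot} holds at a grid time $T$ with $T\varpi(\tau)\le1$, then $\sH(T)\le C\delta$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
The initial values \eqref{init} give $\sM(0)+\sH(0)\le C\delta$. Suppose that \eqref{boot} holds at $T=t_N$ and that $t_{N+1}\varpi\le1$. Then $\sH(t_N)\le C\delta$. During the next step the integral in $\sH$ grows by at most $C\|h^N\|^2_{\ell^2}$. By Proposition \ref{prop:waves} and continuity, the wave system therefore extends to $t_{N+1}$ with $\sM\le C\delta<\vartheta$.

Over this step $w$ and $\cW$ change by $O(\sqrt\delta)$ in $\ell^2$, by \eqref{scheme} and \eqref{osc}. Hence $\|h^{N+1}\|_{\ell^2}\le C\sqrt\delta<\vartheta$, and \eqref{boot} holds at $t_{N+1}$. The constants do not accumulate, because the two propositions are applied afresh on $[0,t_{N+1}]$. Finally $\cW=w^*(g)+O(\sum\rho_\alpha)$, so the choice $g_j=g(t_N,j)$ gives $\cV(w^N)\le C\delta$.
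\end{proof}

Theorem \ref{thm:conv} is deduced in Section \ref{sec:limit}.

\subsection*{Discussion and open problems}

For general $n\times n$ systems and small $BV$ data, convergence is known for Glimm's scheme, for front tracking, for artificial viscosity \cite{BB}, for the Jin--Xin model \cite{B2} and for the semidiscrete upwind scheme \cite{B1}. For fully discrete conservative schemes, the results known to us require special structure: two equations and compensated compactness \cite{D}, or straight characteristic fields \cite{BJ}. The estimates of \cite{BCS} are conditional on a bound for the total variation of the computed solution. The general problem is listed as open in \cite{Br}. Baiti, Bressan and Jenssen \cite{BBJ} showed that, at fixed $\tau$, Godunov's scheme can amplify the total variation by an arbitrarily large factor when a shock speed nearly resonates with the grid.

Theorem \ref{thm:conv} falls short of the classical problem by a power of a logarithm: {\it we do not prove convergence at fixed $\tau$}. A small $\tau$ pushes the resonances to frequencies of order $1/\tau$, where a weak profile has almost no energy. Sonic reference states and large data also remain open. Letting $\tau\to0$ in Theorem \ref{thm:bound} gives the bound for all time for every semidiscrete scheme satisfying our hypotheses.

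Several ingredients come from earlier work. The use of a centre manifold of travelling waves to describe a general solution is due to Bianchini and Bressan \cite{BB}. For such manifolds on a lattice see \cite{BG,B1}, and for the exponentially small effect of time stepping on connecting orbits see \cite{FS}. The control of transversal modes follows Goodman \cite{G}, as in \cite{MZ}. Comparison in relative entropy with a $BV$ function whose shocks are shifted comes from \cite{KV,CKV}, and was used for the inviscid limit of barotropic flow in \cite{CKaV}. Here the shifts are replaced by a velocity field, which treats all families alike. The other main new point is the normal form in Lemma \ref{lem:tw}(b). It makes the production of new waves quadratic in the deviation from a travelling wave, so that $L^2$ estimates control it.

\subsection*{Notation and basic tools}

Constants in $\lesssim$ and $O(\cdot)$ do not depend on $M,\mu,\tau,\vartheta,\delta,T$, unless we say so. The symbol $\iint$ denotes integration over $[0,T]\times\R$. Subscripts $u$ and $v$ on a vector denote its first $n$ and last $r$ components.

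By {\sf A}, $\diff_v\eta$ vanishes exactly at equilibria. Therefore
\begin{equation}\label{struct}
 q=-L(w)\,\diff_v\eta\quad\text{with }\Real L>0,\qquad f(w)=f^*(u)+L'(w)\,\diff_v\eta ,
\end{equation}
with smooth matrices $L,L'$. Also $\eta^*=\eta\circ w^*$ is a strictly convex entropy for \eqref{relaxed}, with flux $\psi\circ w^*$. We normalize the eigenvectors of $\diff f^*$ by $l_i=\diff^2\eta^*r_i$ and $l_i\cdot r_k=\delta_{ik}$. When no argument is shown, $\lambda_i,r_i,l_i$ are evaluated at $0$. The vector $\br_i:=\diff w^*(0)r_i$ satisfies $A_0\br_i=(l_i,0)$.

Let $p_1,p_2\ge0$ satisfy $\partial_tp_k+\partial_xj_k=s_k$. Differentiating the integral of $p_1(x)p_2(y)$ over $x<y$ gives the interaction inequality
\begin{equation}\label{inter}
 \Bigl|\iint(p_1j_2-p_2j_1)\Bigr|\le\sup_t\|p_1\|_{L^1}\Bigl(\sup_t\|p_2\|_{L^1}+\iint|s_2|\Bigr)+\sup_t\|p_2\|_{L^1}\iint|s_1| .
\end{equation}

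We write $\cS p=e^{-|x|/2}*p$, and call $p>0$ {\sf slowly varying} if $|p_x|\lesssim p$. Every $\cS p$ with $p\ge0$ is slowly varying or zero. If $p$ is slowly varying, then $p\lesssim\cS p$, and lattice sums of $p$ are comparable to integrals.

\section{Estimates for the wave system}\label{sec:waves}

We describe the weak travelling waves of the scheme by a state $g\in\R^n$, a signed density $\nu$, and its logarithmic derivative $m$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:tw}
For each family $i$ and all small $\tau$ there are functions $y,a,\gamma,\Lambda,P$ of $(g,\nu,m)$, defined in a fixed neighbourhood of the origin and bounded in $C^4$ uniformly in $\tau$, with the following properties. Put
\[
 W=w^*(g)+\nu y,\qquad Y=a\cdot\partial_g+m\partial_\nu+\gamma\partial_m,\qquad \tY=\partial_\nu+a_m\cdot\partial_g .
\]
Let $U(x)$ be the value of $W$ along the integral curve of $\nu Y$ that passes through $(g,\nu,m)$ at $x=0$, and define the defect
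\[
 \cE=\tau^{-1}\bigl(U(-\tau\Lambda)-U(0)\bigr)+\Phi(U(0),U(1))-\Phi(U(-1),U(0))-Q(U(0)).
\]
\begin{itemize}
\item[(a)] $Y\Lambda=0$. At the origin, $a=r_i$, $YW=\br_i$, $\Lambda=\lambda_i$, $\Lambda_m\le-c$, $P=0$ and $P_{mm}\ge c$.
\item[(b)] If the field is genuinely nonlinear, then $|\cE|\lesssim\varpi(\tau)|\nu|^{1/2}$, with $\varpi\le1$ as in Theorem \ref{thm:bound}, and
\[
 Ya_m=\tY a,\qquad YP_m=\tY P .
\]
\item[(c)] If the field is linearly degenerate, then
\[
 a=r_i(g)+\nu a^1(g),\quad \Lambda=\lambda_i(g)-b(g)m+\nu\Lambda^1(g),\quad P=\tfrac12m^2,\quad\gamma=O(|m|+|\nu|),
\]
and $|\cE_u|\lesssim|\nu|(m^2+\nu^2)$, $|\cE_v|\lesssim|\nu|(|m|+|\nu|)$.
\end{itemize}
\end{lemma}

Fix $\varphi\in C_c^\infty(-1,1)$ with $\varphi\ge0$ and $\sum_j\varphi(x-j)=1$. Let $\kappa$ be the multiple of $1/\cosh(\mu x/2)$ with integral one, so that $|\kappa'|\le\mu\kappa$ and $|\kappa''|\le\mu^2\kappa$. Let $\cK(x)=\int_{-\infty}^x\kappa*\kappa-1_{x>0}$. Then
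\[
 (\cK*\zeta)_x=\kappa*\kappa*\zeta-\zeta,\qquad|\cK|\le1,\qquad\|\cK\|_{L^1}\lesssim1/\mu .
\]

For $\alpha=(i,\pm)$ put $\nu_\alpha=\pm\rho_\alpha$ and $m_\alpha=\partial_x\log\rho_\alpha$. Let $a_\alpha$ and $\sigma_\alpha$ be the values of $a$ and $\Lambda$ at $(g,\nu_\alpha,m_\alpha)$. For $t_N\le t<t_{N+1}$ define
\begin{gather*}
 \bsg_\alpha=\tfrac12e^{-|x|}*\sigma_\alpha,\qquad
 e_\alpha=\mp M\sum_j\varphi(x-j)\,l_i\cdot(h_j^N)_u,\qquad V_\alpha=\bsg_\alpha+e_\alpha,\\
 \zeta=g_x-\sum_\alpha\nu_\alpha a_\alpha,\qquad
 s_\alpha=\kappa*\Bigl((l_i\cdot\kappa*\zeta)_\pm+\mu^3\sum_\beta\rho_\beta(|m_\beta|-\mu)_+\Bigr).
\end{gather*}
Here $z_\pm=\max(\pm z,0)$. Note that $\bsg_\alpha-\partial_x^2\bsg_\alpha=\sigma_\alpha$. The {\sf wave system} is
\begin{align}
 \partial_t\rho_\alpha+\partial_x(V_\alpha\rho_\alpha)&=s_\alpha-\mu^{-1}\rho_{(i,+)}\rho_{(i,-)}=:s'_\alpha,\label{rhoeq}\\
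 g_t+\sum_\alpha J_\alpha&=\cK*\zeta .\label{geq}
\end{align}
From now on we often drop the index $\alpha$. The flux is
\[
 J=\begin{cases}\nu(Va+V_xa_m)&\text{for a genuinely nonlinear field},\\
 \nu Va+\nu^2(V-\lambda_i(g))a^1&\text{for a linearly degenerate field.}\end{cases}
\]
The first part of $s$ turns the remainder $\zeta$ into waves, and the second keeps $m$ small. The last term of \eqref{rhoeq} cancels waves of opposite sign.

Choose $(g_j)$ for which the expression defining $\cV(w^0)$ is less than $\delta$, and start from
\begin{equation}\label{init}
 g=g^0:=\sum_jg_j\varphi(x-j),\qquad
 \rho_\alpha=\omega:=\tfrac\delta4\,\kappa\bigl(\tfrac x4\bigr)+\tfrac14\sum_j|g_{j+1}-g_j|\,\kappa\bigl(\tfrac{x-j}4\bigr).
\end{equation}
Define $\bar m_\alpha$ by $\Lambda(g,\nu_\alpha,\bar m_\alpha)=\bsg_\alpha$, and put
\[
 \cW=w^*(g)+\sum_\alpha\nu_\alpha\,y(g,\nu_\alpha,\bar m_\alpha).
\]
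On $[t_N,t_{N+1})\times[j,j+1)$ we set
\begin{equation}\label{defh}
 h=h_j^N,\quad\theta=\diff_v\eta(w_j^N)-\diff_v\eta(\cW(t_N,j)),\quad\Omega=\sum_{|k|\le4}|h^N_{j+k+1}-h^N_{j+k}| .
\end{equation}
Thus $|e|\lesssim M(|h|+\Omega)$ and $|e_x|+|e_{xx}|+|e_{xxx}|\lesssim M\Omega$. Under \eqref{boot} all these are $o(1)$.

\begin{lemma}\label{lem:point}
The wave system has a solution with $\log(\rho_\alpha/\omega)\in W^{2,\infty}$ and $(g-g^0)/\omega\in W^{1,\infty}$, which can be continued as long as \eqref{boot} holds. It satisfies
\[
 |g|+\rho_\alpha\lesssim\vartheta,\qquad|m_\alpha|\le2\mu,\qquad|\partial_xm_\alpha|\lesssim\mu .
\]
\end{lemma}

\begin{proof}
On each time step $e$ is a given smooth function. In the stated class $V\in W^{3,\infty}$, and $\kappa*\omega+|\cK|*\omega\le C(\mu)\omega$. So \eqref{rhoeq} is a transport equation for $\log(\rho/\omega)$ with right side in $W^{2,\infty}$, and \eqref{geq} is an ordinary differential equation for $(g-g^0)/\omega$ in $W^{1,\infty}$. For a short time the Picard iterates are bounded in these norms. They contract in the norms with one derivative less, since $\zeta$ enters only through convolutions. This gives a local solution. The identities below hold almost everywhere.

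Assume provisionally that $|m|\le3\mu$ and $|m_x|\le\sqrt\mu$. Then $\rho\le3\mu\|\rho\|_{L^1}$, $\|g_x\|_{L^1\cap L^\infty}\lesssim\vartheta$, and $|\bsg_x|+|\bsg_{xx}|\lesssim\mu$. With $D=\partial_t+V\partial_x$,
\begin{equation}\label{Dm}
\begin{gathered}
 D\rho=-\rho V_x+s',\qquad Dm=-V_{xx}-mV_x+(s'/\rho)_x,\\
 Dm_x=-V_{xxx}-mV_{xx}-2m_xV_x+(s'/\rho)_{xx}.
\end{gathered}
\end{equation}
We have $-V_{xxx}=\sigma_x-\bsg_x-e_{xxx}$ and $\sigma_x=\Lambda_mm_x+O(\vartheta)$. Since $|s_x|\le\mu s$ and $|s_{xx}|\le\mu^2s$, it follows that
\[
 Dm_x=(\Lambda_m-s/\rho)m_x+O(\mu)(1+s/\rho).
\]
As $\Lambda_m<0$, this gives $|m_x|\lesssim\mu$.

Next,
\[
 -\bsg_{xx}-m\bsg_x=\tfrac12\int e^{-|x-x'|}\bigl(1-m(x)\,{\rm sgn}(x-x')\bigr)(\sigma(x)-\sigma(x'))\,dx' .
\]
The kernel is positive and $\Lambda$ decreases in $m$. Hence
\[
 Dm\le C(\sup_xm-m)+o(1)+(\mu-m)\,s/\rho .
\]
Where $m\ge2\mu$, we have $m\ge3\mu/2$ on an interval of fixed length, and so $s\ge c\mu^5\rho$. Therefore $\sup m$ cannot cross $2\mu$. The same argument applies to $\inf m$, and the provisional bounds are improved.

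Finally $D\log\rho\ge-C$ and $J_x=O(\rho)$. By \eqref{rhoeq} and \eqref{geq}, the suprema of $\rho/\omega$, $|g|_t/\omega$ and $|g_x|/\omega$ obey linear Gronwall inequalities. So the norms of the solution stay finite on bounded time intervals.
\end{proof}

We now name the error terms. For each $\alpha$ put
\[
 d=m_x-\nu\gamma,\qquad\rho^\perp=\sum_{\beta\ne\alpha}\rho_\beta+|\zeta|+|\cK|*|\zeta|,\qquad S=s+\mu^{-1}\rho_{(i,+)}\rho_{(i,-)} .
\]
Let $\ell=\rho^2(m^2+\rho^2+\bsg_{xx}^2+e^2)$ for a linearly degenerate field, and $\ell=0$ otherwise. The weight in $\sH$ is
\begin{equation}\label{defvarrho}
 \varrho=\sum_\alpha\rho_\alpha+\fn,\qquad
 \fn=\cS\Bigl(|\zeta|+|\cK|*|\zeta|+\sum_\alpha(S_\alpha+\rho_\alpha\rho_\alpha^\perp)\Bigr).
\end{equation}
It is slowly varying and $O(\vartheta)$. We also have $|s'|\le S$ and $|s'_x|+|s'_{xx}|\lesssim\mu S$. From $Y\Lambda=0$ and \eqref{geq},
\begin{equation}\label{sigmax}
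 \sigma_x=\Lambda_md+O(\rho^\perp),\qquad Dg=-\nu V_xa_m+O(\rho^\perp+\rho\,\ell^{1/2}).
\end{equation}
For a linearly degenerate field we have used
\begin{equation}\label{ld}
 V-\lambda_i(g)=-bm+O(\rho+|\bsg_{xx}|+|e|),\qquad\partial_x\lambda_i(g)=O(\rho^2+\rho^\perp).
\end{equation}

\begin{lemma}\label{lem:id}
For any $C^2$ function $\phi(g,\nu,m)$,
\begin{equation}\label{id}
\begin{split}
 (\nu\phi)_t+(\nu V\phi+\nu V_x\phi_m)_x={}&\pm s'\phi+\nu V_xd\,\phi_{mm}+\nu^2V_x(Y\phi_m-\tY\phi)\\
 &+O(\mu S+\rho\rho^\perp+\ell).
\end{split}
\end{equation}
Moreover,
\begin{equation}\label{zeta}
 |\zeta_t+\zeta|\lesssim\sum_\alpha\bigl(\mu S+\rho\rho^\perp+\rho|V_xd|+\ell\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The left side of \eqref{id} is $\pm s'\phi+\nu D\phi+\nu(mV_x+V_{xx})\phi_m+\nu V_x\partial_x\phi_m$. By \eqref{Dm} and \eqref{sigmax},
\[
 \nu D\phi=-\nu^2V_x\tY\phi-\nu(V_{xx}+mV_x)\phi_m+O(\mu S+\rho\rho^\perp+\ell).
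\]
Also $\partial_x\phi_m=\nu Y\phi_m+d\,\phi_{mm}+O(\rho^\perp)$. This proves \eqref{id}.

By \eqref{geq}, $\zeta_t+\zeta=\kappa*\kappa*\zeta-\sum_\alpha\bigl((\nu a)_t+J_x\bigr)$. Apply \eqref{id} with $\phi=a$. We have $a=r_i+O(\mu)$ and $\sum_\alpha\pm s'_\alpha r_i=\kappa*\kappa*\zeta$. For a genuinely nonlinear field the term in $\nu^2V_x$ vanishes by Lemma \ref{lem:tw}(b). For a linearly degenerate field it equals $-\nu^2V_xa^1$. Together with the derivative of the last term of $J$ it gives
\[
 (V-\lambda_i(g))(\nu^2a^1)_x-\nu^2a^1\partial_x\lambda_i(g),
\]
which is $O(\ell+\rho\rho^\perp)$ by \eqref{ld}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:waves}]
Summing over $\alpha$, define
\begin{gather*}
 \sS=\delta+\sum\iint S,\qquad\sI=\sum\iint\rho\rho^\perp,\qquad\sZ=\iint|\zeta|,\\
 \sD=\sum\iint\rho(d^2+\bsg_x^2+\bsg_{xx}^2),\qquad\sL=\sum\iint\ell .
\end{gather*}
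We prove the stronger estimate
\begin{equation}\label{waveest}
 \sM+\sS+\sI+\sZ+\sD+\sL\lesssim\delta+o(1)\sH .
\end{equation}
We use repeatedly that $\iint\rho(e_x^2+e_{xx}^2+e_{xxx}^2)+\iint\rho^2e^2=o(1)\sH$.

{\it Masses and interactions.} Integrating \eqref{rhoeq} gives
\[
 \sup_t\|\rho\|_{L^1}\lesssim\sS\lesssim\delta+\sum\iint s,\qquad\iint\rho_{(i,+)}\rho_{(i,-)}\le\mu\sS .
\]
For two different families we apply \eqref{inter}, noting that $V=\lambda_i+O(\mu)$. Their product then has integral $O(\vartheta\sS)$. Hence
\begin{equation}\label{I}
 \sI\lesssim\mu\sS+o(1)(\sS+\sZ).
\end{equation}

{\it Linearly degenerate fields.} We have
\[
 \frac d{dt}\int\rho^2=\int2\rho^2m(V-\lambda_i(g))-\rho^2\partial_x\lambda_i(g)+2\rho s' .
\]
By \eqref{ld}, the right side is at most $-c\int\rho_x^2+C\int(\rho^4+\rho^2\bsg_{xx}^2+\rho^2e^2+\rho^2\rho^\perp+\rho S)$. Since $\int\rho^4\lesssim\|\rho\|_{L^1}^2\int\rho_x^2$, we obtain
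\begin{equation}\label{L}
 \sL=o(1)(\sS+\sD+\sI+\sH).
\end{equation}

{\it Deviation from travelling waves.} Integrate \eqref{id} with $\phi=P$, which is $O(\mu)$. The term in $\nu^2V_x$ is zero for a genuinely nonlinear field. Otherwise it is $\nu^2V_x\gamma=O(\ell+\rho^2V_x^2)$. Put $\beta=-P_{mm}/\Lambda_m\ge c$. Using \eqref{sigmax} to replace $d$ by $\sigma_x$, we find
\[
 \iint\rho\beta\,\bsg_x\sigma_x\lesssim\mu\sS+\sI+\sL+o(1)(\sD+\sH).
\]
Since $\sigma_x=\bsg_x-\bsg_{xxx}$ and $|(\rho\beta)_x|\lesssim\mu\rho$, an integration by parts shows that the left side dominates $c\iint\rho(\bsg_x^2+\bsg_{xx}^2)$.

Next, \eqref{Dm} and \eqref{sigmax} give
\[
 Dd=\Lambda_md+O\bigl(|\bsg_x|+|\bsg_{xx}|+M\Omega+\rho^\perp+\ell^{1/2}+S/\rho\bigr).
\]
Multiply by $\rho d$ and integrate, using $|d|\lesssim\mu$ on the terms that contain $S$. Combining the two estimates gives
\begin{equation}\label{D}
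 \sD\lesssim\mu\sS+\sI+\sL+o(1)\sH .
\end{equation}

{\it The remainder.} By \eqref{zeta},
\begin{equation}\label{Z}
 \sup_t\|\zeta\|_{L^1}+\sZ\lesssim\delta+\mu\sS+\sI+\sD+\sL+o(1)\sH .
\end{equation}
Pointwise, the right side of \eqref{zeta} is $O(\mu\|\zeta\|_{L^\infty}+\sum\|\rho\|_{L^\infty})$. Hence $\|\zeta\|_{L^\infty}\lesssim\sS$.

{\it The sources.} Write $\sigma'=\sigma-\lambda_i=-b_0m+O(\mu^2+\vartheta)$, where $b_0=-\Lambda_m(0)$. Let $X={\rm sgn}(\sigma')(|\sigma'|-b_0\mu/4)_+^2$. On the support of $X$ we have $-mX\ge\mu|X|/8$. Therefore
\[
 \frac\mu8\int\rho|X|\le-\int\rho_xX=\int\rho X_x\le2\Bigl(\int\rho|X|\Bigr)^{1/2}\Bigl(\int\rho\sigma_x^2\Bigr)^{1/2}.
\]
Since $|X|\ge c\mu^2$ where $|m|\ge\mu$, this yields $\mu^3\int\rho(|m|-\mu)_+\lesssim\int\rho\sigma_x^2$. Thus
\begin{equation}\label{S}
 \sS\lesssim\delta+\sZ+\sD+\sI .
\end{equation}

The constants in \eqref{I}--\eqref{S} do not depend on $\mu$. Substituting each estimate in the next gives $\sS\lesssim\delta+\mu\sS+o(1)(\sS+\sH)$. For $\mu$ and then $\vartheta$ small, \eqref{waveest} follows.
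\end{proof}

\section{Estimates for the perturbation}

Throughout this section we assume the hypotheses of Proposition \ref{prop:pert}. Write $\cW_j^N=\cW(t_N,j)$, and let $R$ be the residual of $\cW$ in the scheme:
\[
 R_j^N=\tau^{-1}(\cW_j^{N+1}-\cW_j^N)+\Phi(\cW_j^N,\cW_{j+1}^N)-\Phi(\cW_{j-1}^N,\cW_j^N)-Q(\cW_j^N).
\]
With $\Theta_j=\Phi(w_j,w_{j+1})-\Phi(\cW_j,\cW_{j+1})$ at time $t_N$, the perturbation satisfies
\begin{equation}\label{heq}
 \tau^{-1}(h_j^{N+1}-h_j^N)=-(\Theta_j-\Theta_{j-1})+Q(w_j)-Q(\cW_j)-R_j .
\end{equation}

Let $\av p$ denote the mean of $p(t,j)$ over $[t_N,t_{N+1}]$. Put $\fd_\alpha=|\sigma_x|+|\bsg_x|+|\bsg_{xx}|+M\Omega$, and add $m^2+\rho^2+\rho|e|$ to it if the field is linearly degenerate. Define the slowly varying functions
\[
 \hat\rho=\sum_\alpha\rho_\alpha,\qquad\ff=\Bigl(\sum_\alpha\cS(\rho_\alpha\fd_\alpha^2+\ell_\alpha)\Bigr)^{1/2},\qquad\fe=\hat\rho^{1/2}\ff+\fn\lesssim\varrho .
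\]
Integration by parts gives $\int\rho m^4\le9\int\rho m_x^2$. Therefore \eqref{waveest} implies
\begin{equation}\label{fest}
 \iint\ff^2+\mu\iint\fn\lesssim\delta+o(1)\sH .
\end{equation}

\begin{lemma}\label{lem:res}
The residual has the form
\[
 R_j^N=M\sum_{\alpha=(i,\pm)}\av{\rho_\alpha}\,(l_i\cdot h_u)\,\br_i+R'+R'',
\]
where $R''_u=0$ and
\[
 |R'|\lesssim\av{\hat\rho}(|h|+\Omega)+\av{\fe+\varpi\hat\rho^{1/2}},\qquad|R''|\lesssim\av\ff .
\]
Moreover, on $[t_N,t_{N+1}]\times[j-4,j+4]$,
\begin{equation}\label{osc}
 {\rm osc}\,\cW+{\rm osc}\,g+|\cW-w^*(g)|+\tau^{-1}|\cW_j^{N+1}-\cW_j^N|\lesssim\av\varrho .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Dm} and \eqref{sigmax}, $|\sigma_t|\lesssim\fd+\rho^\perp+S/\rho$. Since $|m|\le2\mu$, a factor $\rho$ may be moved inside the convolution with $e^{-|x|}$, at the cost of replacing it by $\cS$. Also $\cS(\rho\fd)\lesssim\rho^{1/2}\ff$. Hence, pointwise and for $\beta\ne\alpha$,
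\[
 \rho\bigl(|\bsg_t|+|\bsg_x|+|\bsg_{xx}|+|V_x|+|V_{xx}|+|m-\bar m|+\rho_\beta\bigr)+S+|\cK*\zeta|\lesssim\fe .
\]
For a linearly degenerate field, compare $m(x)$ with nearby values, using $|m_x|\lesssim\fd+\rho^\perp$. This gives $\rho(m^2+\rho^2+\ell^{1/2})\lesssim\fe$ and $\rho(|m|+\rho)\lesssim\ff+\fe$.

Use $(g,\nu,\sigma)$ as coordinates in Lemma \ref{lem:tw}, so that $Y=a\cdot\partial_g+m\partial_\nu$. Evaluate $W$, $a$ and $m$ at the point $\xi_\alpha=(g,\nu_\alpha,\bsg_\alpha)$. The chain rule and \eqref{rhoeq}, \eqref{geq} give
\begin{equation}\label{Wder}
\begin{split}
 \cW_x&=\sum_\alpha\nu_\alpha YW(\xi_\alpha)+O(\fe+|\zeta|),\\
 \cW_t&=-\sum_\alpha(\bsg_\alpha+e_\alpha)\,\nu_\alpha YW(\xi_\alpha)+O(\fe).
\end{split}
\end{equation}
To obtain \eqref{osc}, integrate \eqref{Wder}, and the corresponding relations for $g$ and $\rho$, vertically and then horizontally at a time when $\varrho(t,j)\le\av\varrho$.

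Fix $t'\in[t_N,t_{N+1}]$. Let $\xi^*_\alpha=(g^*,\nu^*,\sigma^*)$ be the integral curve of $\nu Y$ through $\xi_\alpha(t',j)$, and let $U_\alpha=W(\xi^*_\alpha)$. Both are evaluated at $x-j-\sigma^*(t-t')$, and $\sigma^*$ is constant. The quantity
\[
 \Xi=|\nu-\nu^*|+\rho\,(|g-g^*|+|\bsg-\sigma^*|)
\]
vanishes at $(t',j)$. It satisfies
\[
 |\Xi_x|\lesssim\Xi+\fe+|\zeta|,\qquad|\Xi_t|\lesssim\Xi+\fe+\rho|e| .
\]
The other waves affect only $g-g^*$, which carries the factor $\rho$. Integrate first along $t=t'$ and then vertically. For $|x-j|\le1$ we obtain
\[
 \Xi\lesssim\fe^*:=\fe(t',j)+\av\fe+\tau M\av{\hat\rho}(|h|+\Omega).
\]

Consequently we may replace $\nu YW(\xi_\alpha)$ by $U'_\alpha$, and $\bsg\nu YW(\xi_\alpha)$ by $\sigma^*U'_\alpha$, in \eqref{Wder}, with error $O(\fe^*)$. Put $w^\circ=w^*(g(t',j))$. The identity $\cW=w^\circ+\sum(U_\alpha-w^\circ)$ holds at $(t',j)$, so it holds for $|x-j|\le1$ up to $O(\fe^*)$. Since $U_\alpha-w^\circ=O(\rho_\alpha(t',j))$, the functions $\Phi$ and $Q$ act additively on this sum up to products $\rho_\alpha\rho_\beta$ with $\alpha\ne\beta$. Computing $\tau^{-1}(\cW^{N+1}_j-\cW^N_j)$ as $\av{\cW_t}$, we find
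\[
 R_j^N=\sum_\alpha\cE_\alpha-\sum_\alpha\av{e_\alpha\nu_\alpha YW(\xi_\alpha)}+O(\fe^*).
\]
Here $\cE_\alpha$ is the defect at the point $\xi^*_\alpha(t_N,j)$, and it is bounded by Lemma \ref{lem:tw}(b) or (c). The $v$-components of the linearly degenerate defects give $R''$. At $x=j$ we have $-e_\alpha\nu_\alpha=M\rho_\alpha\,l_i\cdot h_u$ and $YW=\br_i+O(\mu)$. Since $M\mu\le1$ and $M\tau\le1$, averaging over $t'$ completes the proof.
\end{proof}

Put $\sT=\sH+\delta$. Because $T\varpi\le1$ and $\varpi\le1$, estimate \eqref{waveest} gives
\begin{equation}\label{defect}
 \iint\varpi^2\hat\rho\lesssim\delta+o(1)\sH,\qquad\int_0^T\|\varpi\hat\rho^{1/2}\|_{L^2}\,dt\lesssim(\delta+o(1)\sH)^{1/2}.
\end{equation}
This is the only place where the length of the time interval is restricted. Extend $R$ as a step function. By Lemma \ref{lem:res}, \eqref{fest} and \eqref{defect}, $\iint|R|^2\lesssim\delta+o(1)\sH$.

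The first term of $R$ damps only the component of $h$ that belongs to the family of the wave. The next lemma shows that the other components cross the wave too quickly to matter.

\begin{lemma}\label{lem:trans}
Let $\mathsf P=\sum_{\alpha=(i,\pm)}\iint\rho_\alpha(l_i\cdot h_u)^2$. Then $\iint\varrho|h|^2\lesssim\mathsf P+o(1)\sT$.
\end{lemma}

\begin{proof}
Until the last sentence of the proof, constants may depend on $M$. Interpolate $h_j^N$ linearly in time, and put $H=\sum_j\varphi(x-j)(h_j(t))_u$. Let $\fg$ be the sum of $\Omega+|\theta|+\av\varrho|h|+|R|$ over the cells at distance at most three. Then
\[
 \iint\fg^2\lesssim\sT,\qquad|H-h_u|+|H_x|\lesssim\fg,\qquad\|H\|_{L^2\cap L^\infty}\lesssim\vartheta .
\]

The translates of $\tilde\varphi(x)=\int_{x-1}^x\varphi$ sum to one, and
\[
 \sum_j\varphi(x-j)(\Theta_j-\Theta_{j-1})=\partial_x\sum_j\tilde\varphi(x-j)\Theta_j .
\]
Hence \eqref{heq}, \eqref{struct} and \eqref{osc} give
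\[
 H_t+\bigl(f^*(g+H)-f^*(g)+O(\fg)\bigr)_x=-\tilde R,\qquad\tilde R=\sum_j\varphi(x-j)(R_j)_u .
\]
By Lemma \ref{lem:res}, \eqref{fest} and \eqref{defect}, $\iint|H||\tilde R|\lesssim\sT$.

Put $H_k=l_k(g)\cdot H$ and $\cI=\sum_{k\ne k'}H_k^2H_{k'}^2$. Write
\[
 l_k(g)\cdot\bigl(f^*(g+H)-f^*(g)\bigr)=\lambda_k(g)H_k+\Psi_k .
\]
Since $|g_t|+|g_x|\lesssim\varrho+|\zeta|$,
\begin{multline*}
 \partial_tH_k^2+\partial_x\bigl(\lambda_k(g)H_k^2+2H_k(\Psi_k+O(\fg))\bigr)\\
 =2\Psi_k\partial_xH_k+O\bigl(\fg^2+(\varrho+|\zeta|)|H|^2+|H||\tilde R|\bigr).
\end{multline*}
Restricting $\Psi_k$ to the coordinate axes gives $\Psi_k=\sum_{k'}\Psi_{kk'}(g,H_{k'})+O(\cI^{1/2})$, with $\Psi_{kk'}=O(H_{k'}^2)$. Up to $O(|g_x||H|^3)$, the product $\Psi_{kk}\partial_xH_k$ is the derivative of a function of size $|H_k|^3$. For $k'\ne k$,
\[
 \Psi_{kk'}\partial_xH_k=\partial_x(H_k\Psi_{kk'})+O\bigl(|H_kH_{k'}|\,\fg+|g_x||H|^3\bigr).
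\]
We arrive at
\[
 \partial_tH_k^2+\partial_x\bigl(\lambda_k(g)H_k^2+O(|H_k|(|H|^2+\fg))\bigr)=\Sigma_k,\qquad\iint|\Sigma_k|\lesssim\sT+\iint\cI .
\]

Apply \eqref{inter} to the pairs $H_k^2,H_{k'}^2$. This gives
\[
 \iint\cI\lesssim\vartheta^2\Bigl(\sT+\iint\cI\Bigr)+\iint\cI^{1/2}(|H|^3+\vartheta\fg).
\]
Since $\int|H|^6\lesssim\|H\|_{L^2}^4\int|H_x|^2$, we conclude that $\iint\cI=o(1)\sT$. Now apply \eqref{inter} to $\rho_\alpha$ and $H_k^2$, with $\alpha=(i,\pm)$ and $k\ne i$:
\[
 \iint\rho_\alpha H_k^2\lesssim\vartheta\sT+\vartheta^2\sS+\iint\rho_\alpha(|H|^3+|H|\fg)=o(1)\sT .
\]
Also $\iint\fn|h|^2\le\vartheta^2\iint\fn=o(1)\sT$. The lemma follows from
\[
 |h|\lesssim|l_i\cdot h_u|+\sum_{k\ne i}|H_k|+|H-h_u|+|\theta|,
\]
whose constant does not depend on $M$, and from $\rho_\alpha\lesssim\vartheta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pert}]
Put
\[
 E^N=\sum_j\bigl(\eta(w_j)-\eta(\cW_j)-\diff\eta(\cW_j)h_j\bigr),\qquad\pi_j=\diff\eta(w_j)-\diff\eta(\cW_j),
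\]
at time $t_N$. Then $E^N$ is comparable to $\|h^N\|^2_{\ell^2}$, and $(\pi_j)_v=\theta_j$. Expand the summand as a function of $(\cW,h)$ and use \eqref{osc}:
\[
 E^{N+1}-E^N\le\sum_j\pi_j\cdot(h_j^{N+1}-h_j^N)+C\sum_j\bigl(|h_j^{N+1}-h_j^N|^2+\tau\av\varrho|h_j|^2\bigr).
\]
We insert \eqref{heq} and treat its three terms in turn.

Put $G_j=F(w_j)-F(\cW_j)$ and $\nabla h_j=h_{j+1}-h_j$. By {\sf C1},
\begin{align*}
 \Theta_j&=\tfrac12(G_j+G_{j+1})-B\nabla h_j+O(\vartheta|\nabla h_j|+\av\varrho|h_j|),\\
 \pi_{j+1}-\pi_j&=A_0\nabla h_j+O(\vartheta|\nabla h_j|+\av\varrho|h_j|).
\end{align*}
For fixed $\cW$, the form $G\cdot\diff_h\pi$ is exact, because $\pi\cdot\diff_hG=\diff_h(\psi(w)-\diff\eta(\cW)F(w))$. It has a primitive that is $O(|h|^2)$ and smooth in $\cW$. By the trapezoidal rule, $\frac12(\pi_{j+1}-\pi_j)\cdot(G_j+G_{j+1})$ is therefore a telescoping term plus $O(\vartheta|\nabla h_j|^2+\av\varrho|h_j|^2)$. Summation by parts gives
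\[
 -\sum_j\pi_j\cdot(\Theta_j-\Theta_{j-1})\le\sum_j\bigl(-c|\nabla h_j|^2+C\av\varrho|h_j|^2\bigr).
\]

By \eqref{struct}, $q(w_j)-q(\cW_j)=-L\theta_j+O(\av\varrho|h_j|)$. So the relaxation term contributes at most $-c|\theta_j|^2+C\av\varrho|h_j|^2$.

For the residual we use $\pi_j\cdot\br_i=l_i\cdot(h_j)_u+O(\vartheta|h_j|)$ and $\pi_j\cdot R''=\theta_j\cdot R''_v$. Finally,
\[
 |h_j^{N+1}-h_j^N|^2\lesssim\tau^2\bigl(\Omega^2+|\theta_j|^2+\av\varrho|h_j|^2+|R_j|^2\bigr),
\]
and the first two terms are absorbed because $\tau$ is small.

Sum over $N$, and use Lemma \ref{lem:res}, \eqref{fest} and \eqref{defect}. We obtain
\[
 \sup_N\|h^N\|_{\ell^2}^2+\iint(\Omega^2+|\theta|^2)+M\mathsf P\lesssim\iint\varrho|h|^2+\delta+o(1)\sH+\sH^{1/2}(\delta+o(1)\sH)^{1/2},
\]
with a constant independent of $M$. By Lemma \ref{lem:trans}, the first term on the right is absorbed once $M$ is large. Then $\sH\lesssim\delta+o(1)\sH$, and the proposition follows.
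\end{proof}

\section{Passage to the limit}\label{sec:limit}

We use the uniqueness theorem of Bressan and Guerra \cite[Theorem 1.1]{BrG}. Assume {\sf B} and the existence of a strictly convex entropy. The standard semigroup is defined on a domain containing all $L^1$ functions of sufficiently small total variation. The theorem states that every entropy weak solution that is continuous in time with values in $L^1$, and takes values in this domain, is a trajectory of the semigroup.

\begin{proof}[Proof of Theorem \ref{thm:conv}]
In both cases $\varpi(\tau)/\Delta x\to0$, and $\cV(w^0)\le2\delta_1$. The physical time is $N\tau\Delta x$. So, on any bounded time interval and for $\Delta x$ small, Theorem \ref{thm:bound} gives
\[
 \|w^\Delta(t)-w^*(g^\Delta(t))\|_{L^2}^2\lesssim\delta_1\Delta x,\qquad{\rm TV}(g^\Delta(t))+\|g^\Delta(t)\|_{L^\infty}\lesssim\delta_1 .
\]
Here $w^\Delta=(u^\Delta,v^\Delta)$ and $g^\Delta$ are the piecewise constant extensions. Also $|w^\Delta|\lesssim\sqrt{\delta_1}$. The scheme is conservative in $u$, so for test functions $\phi$,
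\[
 \Bigl|\int(u^\Delta(t)-u^\Delta(t'))\phi\Bigr|\lesssim(|t-t'|+\Delta t)\|\phi'\|_{L^1}.
\]
By Helly's theorem and the Arzel\`a--Ascoli argument, a subsequence of $w^\Delta$ converges in $L^1_{\rm loc}$, locally uniformly in time, to some $w^*(u)$ with ${\rm TV}(u(t))\lesssim\delta_1$. Summation by parts shows that $u$ is a weak solution of \eqref{relaxed} with data $u^0$. In particular it is Lipschitz continuous in time with values in $L^1$.

The entropy inequality follows as in \cite{T}. Put
\begin{align*}
 \psi^-(w,w')&=\psi(w)+\diff\eta(w)\bigl(\Phi(w,w')-F(w)\bigr),\\
 \psi^+(w,w')&=\psi(w')+\diff\eta(w')\bigl(\Phi(w,w')-F(w')\bigr).
\end{align*}
Taylor expansion and {\sf C1} give $\psi^--\psi^+\ge c|w-w'|^2$ near $0$. Multiply \eqref{scheme} by $\diff\eta(w_j^N)$, use {\sf A}, and absorb the terms of order $\tau^2$. With $\hat\psi=\frac12(\psi^++\psi^-)$ we get
\[
 \eta(w_j^{N+1})-\eta(w_j^N)+\tau\bigl(\hat\psi(w_j^N,w_{j+1}^N)-\hat\psi(w_{j-1}^N,w_j^N)\bigr)\le0 .
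\]
In the limit, $\eta^*(u)_t+\psi(w^*(u))_x\le0$. By \cite{BrG}, $u$ is the semigroup solution. Hence the whole family converges.
\end{proof}

\appendix

\section{Travelling waves of the scheme}\label{app}

We prove Lemma \ref{lem:tw}. Fix $i$ and write $\br=\br_i$, $l=l_i$ and $A=\diff F(0)$. The first $n$ components of $(A-\lambda_i)\br$ vanish, so there is $\bs$ with $\diff Q(0)\bs=(A-\lambda_i)\br$. Since $A_0A$ is symmetric and $\Real A_0\diff Q(0)\le0$,
\begin{equation}\label{b}
 b:=l\cdot\bigl(B\br-(A-\lambda_i)\bs\bigr)_u=A_0\br\cdot B\br-A_0\bs\cdot\diff Q(0)\bs>0 .
\end{equation}
In Steps 1--6 the field is genuinely nonlinear. All cutoff functions are chosen to lie in every Gevrey class of order $s>1$, which is possible by the Denjoy--Carleman theorem.

\smallskip
{\it Step 1. Removing the resonances.} Write
\[
 K_\beta U(x)=\int_0^1U(x-\beta x')\,dx',\qquad G(x)=\Phi(U(x),U(x+1)),\qquad\nabla G=G-G(\cdot-1).
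\]
An exact wave of speed $\sigma$ solves $\sigma K_{\tau\sigma}U'=\nabla G-Q(U)$. We invert $K_{\tau\sigma}$ only at frequencies below a multiple of $1/\tau$.

Let $\chi$ be an even cutoff, equal to one near $0$, and supported where $|\sigma\xi|\le\pi$ for $\sigma$ near $\lambda_i$. The multiplier $\chi(\tau\xi)\,{\rm i}\tau\sigma\xi/(1-e^{-{\rm i}\tau\sigma\xi})$ has a kernel $\tau^{-1}k_\sigma(x/\tau)$. The function $k_\sigma$ and its $\sigma$-derivatives decay like $\exp(-c_s|x|^{1/s})$. Restrict this kernel to $[-1,1]$, normalize its integral to one, and call the result $k$. Then
\begin{equation}\label{kerr}
 \|K_{\tau\sigma}\circ(k\,*)-\chi(-{\rm i}\tau\partial_x)\|_{L^\infty\to L^\infty}\le C_s\exp(-c_s\tau^{-1/s}).
\end{equation}
We study the filtered equation
\begin{equation}\label{filter}
 \sigma U'=k*(\nabla G-Q(U)).
\end{equation}
With a constant of integration $c\in\R^n$ and $e_+(x)=e^{-x}1_{x>0}$, we write it as
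\[
 u=\sigma^{-1}(K_1(k*G_u)-c),\qquad v=e_+*\bigl(v+\sigma^{-1}k*(\nabla G_v-q(U))\bigr).
\]
Abbreviate this system as $U=\mathcal N(U;p)$, where $p=(\sigma,c)$.

\smallskip
{\it Step 2. The centre manifold.} Let $\mathcal N_0$ be the linearization at $U=0$, $\sigma=\lambda_i$, with $k$ replaced by the Dirac mass. The symbol of $I-\mathcal N_0$ is
\[
 \lambda_i^{-1}\,{\rm diag}\bigl(({\rm i}\xi)^{-1}I_n,(1+{\rm i}\xi)^{-1}I_r\bigr)\bigl({\rm i}\lambda_i\xi-{\rm i}A\sin\xi-2(1-\cos\xi)B+\diff Q(0)\bigr).
\]
It is $I+O(1/|\xi|)$ at infinity in a strip around the real axis. For real $\xi\notin2\pi\mathbb Z$ it is invertible by {\sf C1}, as one sees by multiplying the last factor by $A_0$ and taking real parts. For $\xi\in2\pi\mathbb Z\setminus\{0\}$ it is invertible by {\sf C2}, since $\diff Q(0)$ has no nonzero imaginary eigenvalue. At $\xi=0$ its kernel is $\R\br$.

An affine function $U=U_0+\beta x\br$ solves the linearized equations with constant $c$ exactly when
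\[
 \diff Q(0)U_0=\beta(A-\lambda_i)\br,\qquad c=\bigl((A-\lambda_i)U_0-\beta B\br\bigr)_u .
\]
These equations imply
\begin{equation}\label{affine}
 l\cdot c=-b\beta .
\end{equation}
By \eqref{b} there is no Jordan chain, so the inverse symbol has a simple pole at $0$ and no other pole in a thin strip.

Consider continuous functions that grow at most like $e^{\beta_0|x|}$, with $\beta_0>0$ small. By the Fourier--Laplace transform, the solutions of $(I-\mathcal N_0)U=\mathcal F$ in this class are $U=z\br+\mathcal T\mathcal F$, with $z=l\cdot u(0)$. Up to a constant multiple of $\br$, the operator $\mathcal T$ is the sum of the identity, a convolution with an exponentially decaying kernel, and $\br$ times the primitive of a linear form in $\mathcal F$.

Let $\mathfrak c(U)$ be $U$ times a cutoff to a small ball, and consider
\begin{equation}\label{fix}
 U=z\br+\mathcal T(\mathcal N-\mathcal N_0)(\mathfrak c(U)).
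\end{equation}
As $\tau\to0$, the kernels of $K_1\circ(k\,*)$ and $e_+*k$ converge in weighted $L^1$ to those of $K_1$ and $e_+$. Thus, if the ball, $|\sigma-\lambda_i|$ and $\tau$ are small, \eqref{fix} is a contraction for all growth rates in a prescribed compact subinterval of $(0,\beta_0]$.

The standard smoothness theorem for such contractions on a scale of weighted spaces \cite{VG} now applies. For any prescribed integer $K$, the fixed point $U(\cdot\,;z,p)$ is $C^K$ in $(z,p)$, and the bounds are uniform in $\tau$. We fix $K$ large enough to absorb the finite losses of derivatives below.

For $(z,p)$ near the origin $(0,(\lambda_i,0))$, the cutoff is inactive on $[-4,4]$, so \eqref{filter} holds on $[-1,1]$. Put $W(z,p)=U(0)$ and $\nu(z,p)=l\cdot u'(0)$. By uniqueness and translation invariance, $U(x)=W(z(x),p)$, where $z'=\nu(z,p)$. Small constant solutions are fixed points. Hence $\{\nu=0\}$ consists exactly of the equilibria $w^*(u)$, with $c=f^*(u)-\sigma u$. We define
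\[
 Y=\partial_z,\qquad m=Y\nu,\qquad\gamma=Ym,\qquad\Lambda=\sigma .
\]

\smallskip
{\it Step 3. The defect.} Differentiating the equation gives $U'=\mathcal G(U)$. The map $\mathcal G$ is the sum of two parts. One is linear and involves only differences of $U$ and $\diff Q(0)U$. The other consists of shifts and uniformly bounded convolutions of smooth functions of $\mathfrak c(U)$. By the form of $\mathcal T$, $U$ is a Lipschitz multiple of $\br$ plus a bounded function. So $U'$ is bounded, and repeated differentiation bounds every $\|U^{(j)}\|_{L^\infty}$, $j\ge1$, uniformly in $\tau$.

In the analytic case, the derivatives of $\mathcal G$ of order $1\le j'\le j$ are bounded on $L^\infty$ by $j'!\,(Cj^{s-1})^{j'}$. Cauchy's method of majorants, with the equation $Z'=C/(1-Cj^{s-1}Z)$, then gives $\|U^{(j)}\|_{L^\infty}\le(Cj^s)^j$. The same bounds hold for the bounded function $\Gamma=(\nabla G-Q)(\mathfrak c(U))$.

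By \eqref{filter}, $\cE$ is the value at $0$ of $\Gamma-K_{\tau\sigma}(k*\Gamma)$. The function $(1-\chi(\xi))\xi^{-j}$ has $H^1$ norm at most $C^j$. Therefore
\[
 \|(1-\chi(-{\rm i}\tau\partial_x))\Gamma\|_{L^\infty}\le(C\tau)^j\|\Gamma^{(j)}\|_{L^\infty}.
\]
Together with \eqref{kerr}, this shows that $\sup|\cE|=O(\tau^j)$ for all $j$. In the analytic case we take $j$ close to a small multiple of $\tau^{-1/s}$, and obtain $\sup|\cE|\le C_s\exp(-c_s\tau^{-1/s})$. Define $\varpi(\tau)^2=\sup|\cE|$, the supremum including all genuinely nonlinear fields. Since also $|\cE|\lesssim|\nu|$, we get $|\cE|\lesssim\varpi|\nu|^{1/2}$.

\smallskip
{\it Step 4. The manifold at the origin.} The equilibrium direction $\diff u=r_i$, $\diff\sigma=0$ has $\diff p=0$ and $\diff z=1$. So it is $Y$, and $m=0$, $YW=\br$ at the origin. Every variation of $U$ at the origin is then the affine function $\diff W+x\,\diff\nu\,\br$. The first moment of $k$ is $O(\tau)$. After changing $b$ by $O(\tau)$, \eqref{affine} gives
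\begin{equation}\label{dc}
 l\cdot\diff c=-b\,\diff\nu\qquad\text{at the origin.}
\end{equation}
It also follows that $(u,\nu,\sigma)$ are local coordinates.

At an equilibrium, $e^{mx}YW$ solves the linearized equations with $\diff p=0$. The $v$-equations give $YW=\diff w^*(u)r'+m\bs+o(m)$, with $r'$ close to $r_i$. Multiplying the $u$-equations by $l_i(u)$ then gives $\lambda_i(u)-\sigma=bm+o(m)$, as the point tends to the origin. Hence, on the tangent space of $\{\nu=0\}$ at the origin,
\begin{equation}\label{dm}
 b\,\diff m=\diff\lambda_i\,\diff u-\diff\sigma .
\end{equation}
In particular $\nu_{zz}=\diff\lambda_i\,r_i/b\ne0$, by genuine nonlinearity. These nondegeneracies are uniform in $\tau$, and so are the bounds in the next two steps.

\smallskip
{\it Step 5. The normal form.} By the Morse lemma with parameters, $\nu=\pm(\tilde z^2-\tilde c(p))$ for a suitable coordinate $\tilde z(z,p)$. By Whitney's theorem on even functions \cite{W}, every smooth function can be written as $\phi_0(\tilde z^2,p)+\tilde z\phi_1(\tilde z^2,p)$. On $\{\nu=0\}$ it is therefore affine in $\tilde z$, with coefficients depending smoothly on $p$. Apply this to $u$ and to $z$, and eliminate $\tilde z$. We obtain smooth functions $\hat u,\hat r$ with
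\[
 u=\hat u(p)+z\,\hat r(p)\quad\text{on }\{\nu=0\}.
\]
At the origin $\hat u=0$ and $\hat r=r_i$. For a shock profile, this line is the chord joining its end states.

Let $\mathcal D$ be the distribution spanned by
\[
 Y,\qquad T_0=\partial_\sigma-\hat u(p)\cdot\partial_c,\qquad T_1=\hat r(p)\cdot\partial_c .
\]
Clearly $[Y,\mathcal D]\subset\mathcal D$. At the origin, \eqref{dc} and \eqref{dm} give $T_1\nu=-1/b$, $T_0\nu=0$ and $T_0m=-1/b$. So $\diff z,\diff\nu,\diff m$ form a coframe on $\mathcal D$. Let $Z\in\mathcal D$ be defined by $Zz=Z\nu=0$ and $Zm=1$.

On $\{\nu=0\}$, the vector $T_0-zT_1$ changes $\sigma$ and keeps the equilibrium fixed. Hence $Z$ is a multiple of it, and $ZW=0$ there. Define $g$ by $Zg=0$, with $g=u$ on $\{m=0\}$. Then $(g,\nu,m)$ are coordinates, $Z=\partial_m$ and $l\cdot g=z$. Also $W=w^*(g)$ on $\{\nu=0\}$, so that $W=w^*(g)+\nu y$. Put $a=Yg$. Then $l\cdot a=1$, and at the origin $a=r_i$ and $\Lambda_m=-b$.

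The field $\tY=[Z,Y]-\gamma_mZ$ belongs to $\mathcal D$, and hence so does
\[
 [Y,\tY]=(Ya_m-\tY a)\cdot\partial_g-(\tY\gamma)\,\partial_m .
\]
This vector annihilates $\nu$, and it annihilates $z$ because $l\cdot a=1$. It is therefore a multiple of $Z$. This proves $Ya_m=\tY a$.

\smallskip
{\it Step 6. The function $P$.} Let $\beta_1=(\sigma-\lambda_i)\,l\cdot\diff c$. This one-form depends only on $p$, so $\iota_Y\diff\beta_1=0$. Solve $Z\phi=\beta_1(Z)$ with $\phi=0$ on $\{m=0\}$, and put $\beta=\beta_1-\diff\phi$. Then $\beta(Z)=0$, and $\beta$ vanishes at the origin.

Define $P=\beta(Y)$. Since $\diff\beta(Z,Y)=0$, we have $P_m=\beta([Z,Y])=\beta(\tY)$. Therefore
\[
 YP_m-\tY P=\diff\beta(Y,\tY)+\beta([Y,\tY])=0 .
\]
At the origin $P=0$, and $\diff\beta=-b\,\diff\sigma\wedge\diff\nu$ by \eqref{dc}. So $P_{mm}=\diff\beta(Z,\tY)=b^2$ there. This completes the proof of (a) and (b).

\smallskip
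{\it Step 7. Linearly degenerate fields.} Take $y=y(g)$, and take $a,\Lambda,P$ of the form given in (c). Define $\gamma$ by $Y\Lambda=0$. Then $\gamma=O(|m|+|\nu|)$, because $\diff\lambda_i\,r_i\equiv0$ and $b(g)$ will be positive. Along integral curves,
\[
 U'=\nu YW,\qquad U''=\nu mYW+\nu^2Y^2W,\qquad U'''=O(|\nu|(m^2+\nu^2)).
\]
Let $\br(g),\bs(g),B(g)$ be the analogues of $\br,\bs,B$ at $w^*(g)$. Choose $y=\bs(g)+\diff w^*(g)y'(g)$. By Taylor expansion of the defect, the smooth function $\cE/\nu$ then vanishes at $\nu=m=0$. At such points the derivatives of its first $n$ components in $m$ and $\nu$ are, respectively,
\begin{gather*}
 (\diff f^*-\lambda_i)y'+br_i+\bigl((\diff F-\lambda_i)\bs-(B-\tfrac\tau2\lambda_i^2)\br\bigr)_u,\\
 (\diff f^*-\lambda_i)a^1-\Lambda^1r_i+(\text{terms determined by }y).
\end{gather*}
Everything here is evaluated at $g$. Since $\lambda_i$ is simple, we can choose $(y',b)$, and then $(a^1,\Lambda^1)$, so that both expressions vanish. The value $b(0)$ differs from \eqref{b} by $O(\tau)$, so it is positive. This proves (a) and (c). \qed

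\end{document}
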